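# The approximability of norm maximization over polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problem of maximizing the Euclidean norm over a polytope given by $m$ inequalities in $\mathbb R^d$. The best known polynomial-time ratio was $O(\sqrt{d/\log d})$, which is optimal for convex bodies given by an oracle. We give a deterministic algorithm with ratio $O((d\log d)^{1/4})$. It extends to linear images of polytopes in $\mathbb R^r$, with ratio $O((r\log d)^{1/4})$, and in that setting the exponent $1/4$ is optimal under the randomized Exponential Time Hypothesis. For centrally symmetric polytopes we determine the threshold in terms of $m$, including its leading constant: it is $\sqrt{2\ln m}$, unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log\log n)})$. Under the same assumption, the threshold for the width of $m$ points is $\Theta(\sqrt{\log m})$.

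## 1. Introduction

Let $P=\{x\in\mathbb R^d:\langle a_i,x\rangle\le b_i,\ i\in[m]\}$ be a nonempty bounded rational polytope, and let $B$ be a rational $r\times d$ matrix with $r\le d$. Write $|\cdot|$ for the Euclidean norm. We want to approximate

$$R(BP)=\max_{x\in P}|Bx|.$$

The case $B=I$ is the classical norm maximization problem. General $B$ covers convex quadratic objectives of rank $r$, and polytopes in $\mathbb R^r$ given by extended formulations. An instance is *symmetric* if $B=I$ and $P$ is given by $m/2$ slabs $|\langle a_i,x\rangle|\le b_i$ with $b_i>0$. An $\alpha$-approximation is a number $\rho$ with $\rho\le R\le\alpha\rho$.

### Previous results

Knauer, König and Werner [15] proved that norm maximization is W[1]-hard with parameter $d$, and studied the cost of approximating it. For polynomial time, the best results I know are the following.

* **General polytopes.** Brieden, Gritzmann, Kannan, Klee, Lovász and Simonovits [5] obtained the ratio $O(\sqrt{d/\log d})$ and proved it optimal in the oracle model, even with randomization. Brieden [4] excluded constant ratios unless P = NP. Bhattiprolu's theorem on subspace distortion [3] excludes the ratio $2^{(\log d)^{1-\varepsilon}}$, unless NP has randomized quasipolynomial-time algorithms.
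* **Symmetric polytopes.** Nemirovski, Roos and Terlaky [19] showed that the semidefinite relaxation is within a factor $\sqrt{2\ln m}$ of $R$. For the polar problem of computing the width of a point set, Varadarajan, Venkatesh, Ye and Zhang [21] excluded the ratio $(\log m)^\delta$ for some $\delta>0$, unless NP has quasipolynomial-time algorithms.

### New results

**Theorem 1.** There is a deterministic polynomial-time $O((r\log 2d)^{1/4})$-approximation algorithm for $R(BP)$ and for the diameter of $BP$. It returns points attaining the reported values. In particular, norm maximization has an $O((d\log 2d)^{1/4})$-approximation, for any number of inequalities.

The Exponential Time Hypothesis (ETH) says that, for some $\delta>0$, 3SAT on $n$ variables has no $O(2^{\delta n})$-time algorithm. Randomized ETH says the same for bounded-error algorithms.

**Theorem 2.** Under randomized ETH, no randomized polynomial-time algorithm approximates $R(BP)$ within a factor $o((r/\log r)^{1/4})$.

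The instances that defeat a given algorithm have size $r^{O(1)}$. On them, Theorems 1 and 2 differ by a factor $O(\sqrt{\log r})$.

**Theorem 3.** Let $\varepsilon>0$. Unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log\log n)})$, no polynomial-time algorithm approximates $R(P)$ on symmetric instances within $(1-\varepsilon)\sqrt{2\ln m}$.

Thus the bound of [19] is optimal among all polynomial-time algorithms, including its leading constant.

**Theorem 4.** Let $\varepsilon>0$ and $B=I$.

* **(a)** On symmetric instances, approximation within $(\log m)^{1/2-\varepsilon}$ is NP-hard.
* **(b)** There is an absolute constant $c>0$ such that, under ETH, no polynomial-time algorithm has ratio $d^c$, even on symmetric instances.
* **(c)** On general instances, approximation within $2^{(\log d)^{1-\varepsilon}}$ is NP-hard.

Section 7 transfers the lower bounds to width, to other radii, and to all $\ell_p$ norms with $p<\infty$.

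One gap remains. Theorem 2 uses $r\ll d$. For $B=I$, our results place the optimal exponent of $d$ in $[c,1/4]$ under ETH, but do not determine it. The instances in Theorem 4(b) have superpolynomially many inequalities in terms of $d$.

## 2. Two standard tools

**Limited independence.** For fixed $w$, a $w$-wise independent uniform family of maps $\Sigma\to\{0,1\}^e$ can be listed in time $(2^e|\Sigma|)^{O(w)}$, using polynomials over a field of characteristic two. If $s$ is a 4-wise independent sign vector, then $\mathbb E\langle s,z\rangle^2=|z|^2$ and $\mathbb E\langle s,z\rangle^4\le3|z|^4$. Hölder's inequality gives

$$|z|/\sqrt3\ \le\ \mathbb E|\langle s,z\rangle|\ \le\ |z|. \tag{1}$$

We take such families of sign vectors to be closed under negation.

**Weights.** Our reductions may use an objective $\sum_j\omega_jx_j^2$ with rational $\omega_j\ge0$, over a polytope contained in $[-2,2]^d$. Given $\zeta>0$, choose positive rationals $\gamma_j$ with $\omega_j\le\gamma_j^2\le\omega_j+\zeta/(4d)$ and substitute $y_j=\gamma_jx_j$. This preserves $d$, $m$ and symmetry. The new value of $R^2$ exceeds the weighted optimum by an amount between $0$ and $\zeta$.

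## 3. The algorithm: proof of Theorem 1

We solve one linear program, with value $\tau$. Rounding its primal solution gives a chord of $BP$ of length $\Omega(\tau/\sqrt{r\log m})$. Its dual solution encloses $BP$ in a polytope of radius $\tau$ with few vertices, and these vertices supply directions in which to optimize. One of the two procedures must find a long chord.

The dual is a linear-decision-rule certificate of a kind used in robust optimization (see [16, Appendix B.3]). The rounding follows [19]. Hopkins and Tiegel [13] use a short list of test directions in their algorithm for the $2\to q$ norm.

Put $\ell=\lceil\log_2 2m\rceil$ and let $t\ge1$ be an integer.

### Step 1: the linear program

Let $G\subseteq\{\pm1\}^r$ be a 4-wise independent family, and put $N(z)=\mathbb E_{g\in G}|\langle g,z\rangle|$. Over $x_0\in\mathbb R^d$ and $Y\in\mathbb R^{d\times r}$, solve

$$\tau=\max\big\{\operatorname{tr}(BY):\ \langle a_i,x_0\rangle+N(Y^{T}a_i)\le b_i\ \text{ for all }i\big\}. \tag{2}$$

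With one auxiliary variable for each absolute value, this is a linear program of polynomial size. It is feasible with $Y=0$. It is bounded because, by (1), feasibility implies $x_0+Yz\in P$ whenever $|z|\le1/\sqrt3$.

An optimal dual solution consists of numbers $c_i\ge0$ and $\varphi_{i,g}\in[-c_i,c_i]$ with

$$\sum_i c_ia_i=0,\qquad \sum_i\mathbb E_g[\varphi_{i,g}\,g]\,a_i^T=B,\qquad \sum_ic_ib_i=\tau .$$

Set $u_i=\mathbb E_g[\varphi_{i,g}g]/c_i$, or $u_i=0$ if $c_i=0$. Then $\langle u_i,z\rangle\le N(z)\le|z|$ for every $z$, so $|u_i|\le1$. We have

$$\sum_i c_ia_i=0,\qquad \sum_ic_iu_ia_i^T=B,\qquad \sum_ic_ib_i=\tau. \tag{3}$$

Keep the $u_i$ fixed and replace $c$ by a basic nonnegative solution of (3). Its support $I$ has at most $dr+d+1\le3d^2$ elements.

For $x\in P$ put $\lambda_i(x)=c_i(b_i-\langle a_i,x\rangle)\ge0$. By (3), for all $x,x'\in P$,

$$\sum_{i\in I}\lambda_i(x)=\tau,\qquad Bx-Bx'=\sum_{i\in I}\big(\lambda_i(x')-\lambda_i(x)\big)u_i. \tag{4}$$

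If $\tau=0$, then $BP$ is a point. Assume from now on that $\tau>0$.

### Step 2: a chord from the primal

Let $s_i=b_i-\langle a_i,x_0\rangle$ and $w_i=Y^Ta_i/s_i$. If $s_i=0$, then $Y^Ta_i=0$, and we put $w_i=0$. By (1) and (2), $|w_i|^2\le3$.

For uniform $g\in\{\pm1\}^r$, comparison with Gaussian moments gives

$$\mathbb E\langle w_i,g\rangle^{2\ell}\le(2\ell-1)!!\,3^\ell\le(3\ell)^\ell.$$

Put $\kappa=\sqrt{6\ell}$ and

$$\Psi(g)=\frac{\langle g,BYg\rangle}{\tau}-\sum_{i=1}^m\Big(\frac{\langle w_i,g\rangle}{\kappa}\Big)^{2\ell}.$$

Then $\mathbb E\Psi\ge1-m2^{-\ell}\ge1/2$. The method of conditional expectations finds $g$ with $\Psi(g)\ge1/2$. It runs in polynomial time, since the first $2\ell$ moments of a sum of independent terms can be computed exactly, one term at a time, by the binomial formula.

Let $M=\max_i|\langle w_i,g\rangle|$. Since $Yg\ne0$ and $P$ is bounded, $M>0$. Both points $x_0\pm Yg/M$ lie in $P$. Moreover,

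$$\frac{\langle g,BYg\rangle}{\tau}\ge\frac12+\Big(\frac M\kappa\Big)^{2\ell}\ge\frac M{2\kappa}.$$

The distance between the images of these two points is therefore

$$\frac{2|BYg|}{M}\ \ge\ \frac{2\langle g,BYg\rangle}{M\sqrt r}\ \ge\ \frac{\tau}{\sqrt{6\ell r}}. \tag{5}$$

### Step 3: chords from the dual

For every vector

$$v=\sum_{j=1}^t(u_{i_j}-u_{i'_j}),\qquad i_j,i'_j\in I,$$

compute a maximizer and a minimizer of $\langle v,Bx\rangle$ over $P$. Among these pairs and the pair from Step 2, return one whose images are farthest apart. Call that distance $L$. For every listed $v$ and every $z\in BP-BP$,

$$\langle v,z\rangle\le L|v|. \tag{6}$$

### Analysis

Let $z=Bx-Bx'$ have length $\Delta=\operatorname{diam}(BP)$. As in Maurey's sampling argument, draw all indices independently, with $i_j$ from $\lambda(x')/\tau$ and $i'_j$ from $\lambda(x)/\tau$. By (4), the vector $V=\tau v/t$ satisfies

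$$\mathbb EV=z,\qquad \mathbb E|V|^2\le\Delta^2+2\tau^2/t.$$

Using (6) and then (5),

$$\Delta^2=\mathbb E\langle V,z\rangle\le L\,\mathbb E|V|\le L\sqrt{\Delta^2+12\ell rL^2/t}.$$

Hence $\alpha=\Delta/L$ satisfies $\alpha^4\le\alpha^2+12\ell r/t$, and so

$$\alpha^2\le1+\sqrt{12\ell r/t}.$$

The running time is $(2d)^{O(t)}$ times a polynomial in the input size. For $t=\lceil\ell/\log_2 2d\rceil$ this is polynomial, and $\alpha=O((r\log2d)^{1/4})$.

Finally, let $\rho$ be the larger norm of the two returned images. Then $\rho\ge L/2$, so $R(BP)\le\rho+\Delta\le(1+2\alpha)\rho$. ∎

## 4. The exponent 1/4 is optimal: proof of Theorem 2

We encode assignments by Reed–Solomon fingerprints and then compress the objective with a random matrix.

Fix an integer $h\ge2$. Given a 3-CNF formula on $n$ variables, with $n$ large, split the variables into $h$ groups of size at most $\lceil n/h\rceil$. Choose a prime $q$ with

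$$2^{n/h^2+1}\le q\le2^{n/h^2+3}.$$

Since $q^h\ge2^{\lceil n/h\rceil}$, we can identify the assignments to group $j$ with a set $F_j$ of polynomials of degree less than $h$ over $\mathbb F_q$.

### The polytope

For $j\in[h]$, $f\in F_j$, $a\in\mathbb F_q$ and $\sigma\in\mathbb F_q^h$, introduce nonnegative variables $\rho_j(f)$, $\mu(a,\sigma)$ and $\xi_{a,\sigma,j}(f)$. Impose

$$\sum_f\rho_j(f)=1,\qquad \sum_\sigma\xi_{a,\sigma,j}(f)=\rho_j(f),\qquad \sum_f\xi_{a,\sigma,j}(f)=\mu(a,\sigma),$$

$$\xi_{a,\sigma,j}(f)=0\quad\text{whenever }f(a)\ne\sigma_j.$$

For every clause $C$ and every $(a,\sigma)$, also impose

$$\sum_{\text{literals }y\in C}\ \ \sum_{f\in F_{j(y)}:\ f\text{ makes }y\text{ true}}\xi_{a,\sigma,j(y)}(f)\ \ge\ \mu(a,\sigma), \tag{7}$$

where $j(y)$ is the group of the variable in $y$.

This defines a polytope $P$ on which $\|\mu\|_1=q$. Its description has size $q^{O(h)}\operatorname{poly}(n)=2^{O(n/h)}$, with an absolute constant in the exponent.

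**Satisfiable formulas.** Let $(f_1,\dots,f_h)$ be a satisfying assignment, and put $\sigma(a)=(f_1(a),\dots,f_h(a))$. Set $\rho_j(f_j)$, $\mu(a,\sigma(a))$ and $\xi_{a,\sigma(a),j}(f_j)$ to $1$, and all other variables to $0$. This is a point of $P$ at which $\mu$ has exactly $q$ nonzero entries, all equal to $1$. In particular, if $P$ is empty we can reject the formula.

**Unsatisfiable formulas.** We claim that every point of $P$ satisfies

$$|\mu|^2\le3h^2. \tag{8}$$

Fix $(a,\sigma)$ with $\mu(a,\sigma)>0$. Suppose that every $j$ had an $f_j$ with $\xi_{a,\sigma,j}(f_j)>\frac23\mu(a,\sigma)$. A clause falsified by $(f_1,\dots,f_h)$ would then violate (7). So for some $j$, all the numbers $\xi_{a,\sigma,j}(f)$ are at most $\frac23\mu(a,\sigma)$. For that $j$, summing over ordered pairs,

$$\sum_{f\ne f'}\xi_{a,\sigma,j}(f)\,\xi_{a,\sigma,j}(f')=\mu(a,\sigma)^2-\sum_f\xi_{a,\sigma,j}(f)^2\ge\tfrac13\mu(a,\sigma)^2.$$

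On the other hand, for all $a,j,f,f'$,

$$\sum_\sigma\xi_{a,\sigma,j}(f)\,\xi_{a,\sigma,j}(f')\le\rho_j(f)\rho_j(f')\,\mathbf 1[f(a)=f'(a)].$$

Distinct polynomials in $F_j$ agree at fewer than $h$ points. Summing over $a$, $j$ and $f\ne f'$ gives $|\mu|^2/3\le h^2$, which is (8).

### Compressing the objective

We use the restricted isometry theorem for random sign matrices [2]. For an absolute constant $C_0$ and $r=\lceil C_0s\ln N\rceil$, a uniform matrix $\Phi\in\{\pm1\}^{r\times N}$ satisfies, with probability at least $0.99$,

$$\tfrac12\sqrt r\,|z|\le|\Phi z|\le\tfrac32\sqrt r\,|z|\qquad\text{for all $s$-sparse }z.$$

Take $N=q^{h+1}$ and $s=q^2$, and let $B$ send a point of $P$ to $\Phi\mu$. Then $r=\Theta(hq^2\log q)\le d$. Condition on the event above.

In the satisfiable case, $R(BP)\ge\frac12\sqrt{rq}$.

In the unsatisfiable case, sort the entries of $\mu$ in decreasing order and cut them into blocks $\mu^0,\mu^1,\dots$ of $s$ entries each. Then $|\mu^{i+1}|\le\|\mu^i\|_1/\sqrt s$. By (8),

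$$|\Phi\mu|\le\tfrac32\sqrt r\sum_i|\mu^i|\le\tfrac32\sqrt r\Big(|\mu|+\frac{\|\mu\|_1}{\sqrt s}\Big)\le\tfrac92h\sqrt r .$$

The gap between the two cases is at least $\sqrt q/(9h)=\Omega_h((r/\log r)^{1/4})$. A polynomial-time algorithm with ratio $o((r/\log r)^{1/4})$ would therefore decide 3SAT with bounded error in time $2^{O(n/h)}$. The constant in the exponent does not depend on $h$, so taking $h$ large contradicts randomized ETH. ∎

## 5. The sharp symmetric threshold: proof of Theorem 3

A symmetric polytope cannot force its variables to be nonnegative. We must therefore decode signed vectors, whose entries can cancel. We use two devices: Lemma 5 forces a long vector to have a large entry, and an extrapolation identity controls the cancellation.

Decoding large entries by means of smooth label cover is an established approach to geometric problems [12, 6]. Smoothness in the sense of Khot [14] would make our instances too large. The extrapolation that replaces it is inspired by lossy population recovery [17].

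### 5.1 Forcing a large entry

**Lemma 5.** For every $\varepsilon>0$ there are constants $J\in\mathbb N$ and $c>0$ with the following property. Given a finite set $\Sigma$ and a power of two $k\ge2$, one can list a set $H\subseteq\{\pm1\}^\Sigma$ in time $(2J)^k(k|\Sigma|)^{O_\varepsilon(1)}$ such that every $\mu\in\mathbb R^\Sigma$ with $\max_{s\in H}|\langle s,\mu\rangle|\le1$ satisfies

$$|\mu|^2\le\frac{1+\varepsilon}{2k\ln 2J}\qquad\text{or}\qquad\|\mu\|_\infty\ge\frac ck .$$

*Proof.* For independent standard Gaussians $g_j$, we have $\mathbb E\max_{j\le J}|g_j|\sim\sqrt{2\ln J}$. Fix $J$ so large that this expectation exceeds

$$A:=\sqrt{2\ln(2J)/(1+\varepsilon)}.$$

Take a $w$-wise independent uniform family of maps

$$a\mapsto(h(a),s_1(a),\dots,s_J(a))\in[k]\times\{\pm1\}^J,$$

where the constant $w$ is chosen below. For each map, and each choice of $(j_b,e_b)\in[J]\times\{\pm1\}$ for $b\in[k]$, put the vector $a\mapsto e_{h(a)}s_{j_{h(a)}}(a)$ into $H$. The hypothesis on $\mu$ says that, for each map,

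$$\sum_{b=1}^k\max_{j\le J}|Y_{b,j}|\le1,\qquad\text{where }Y_{b,j}=\sum_{a:\,h(a)=b}s_j(a)\mu(a). \tag{9}$$

Assume $\mu\ne0$, fix $b$, and let $X_j=\sqrt k\,Y_{b,j}/|\mu|$. We claim that there are $w$ and $\eta>0$, depending only on $\varepsilon$, such that

$$\sqrt k\,\|\mu\|_\infty\le\eta|\mu|\quad\Longrightarrow\quad\mathbb E\max_j|X_j|\ge A. \tag{10}$$

Under full independence, $X$ is a sum of independent centered vectors with entries bounded by $\eta$, and its covariance is the identity. Its joint cumulants of order $p\ge3$ are $O_p(\eta^{p-2})$. So each mixed moment tends to the Gaussian one as $\eta\to0$, uniformly in $k$, $\Sigma$ and $\mu$. Moments of degree at most $w$ are the same under $w$-wise independence.

If the claim failed, there would be counterexamples with $w\to\infty$ and $\eta\to0$. By the method of moments, they would converge in law to a standard Gaussian vector in $\mathbb R^J$. Fatou's lemma would give $\liminf\mathbb E\max_j|X_j|>A$, a contradiction. This proves the claim.

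If the premise of (10) holds, taking expectations in (9) gives $\sqrt k\,|\mu|A\le1$, which is the first alternative. If the first alternative fails, we therefore have $\|\mu\|_\infty>\eta|\mu|/\sqrt k>\eta/(Ak)$. Take $c=\eta/A$. ∎

### 5.2 The games

By the PCP theorem [1] (see also [11]), there is $\gamma>0$ for which the following problem is NP-hard. Given a formula of size $n$ with three distinct variables per clause, decide whether it is satisfiable or every assignment falsifies at least a $\gamma$ fraction of the clauses.

In the clause–variable game, one player receives a random clause and answers with one of its seven satisfying assignments. The other receives a random variable of that clause and answers with a bit. They win if the answers agree. By Raz's theorem [20], there is a constant $\beta<1$ such that, in the NO case, the $j$-fold parallel repetition has value at most $\beta^j$.

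We use the following variant. A *left question* $u$ is a uniform $T$-tuple of clauses. Its label set $\Sigma_u$ consists of the $7^T$ tuples of satisfying assignments. For $\theta\in[0,1]$, draw a *right question* $v\sim_\theta u$ by replacing each clause of $u$, independently with probability $\theta$, by a uniformly chosen one of its variables. A label in $\Sigma_v$ gives a satisfying assignment for each clause coordinate and a bit for each variable coordinate. Let $\pi_{uv}:\Sigma_u\to\Sigma_v$ be restriction. In the game $G_\theta$, the answers $a,b$ win if $\pi_{uv}(a)=b$.

Condition on the set of replaced coordinates and on the clauses in the other coordinates. What remains is a repeated clause–variable game. Hence, in the NO case,

$$\operatorname{val}(G_\theta)\le(1-\theta+\theta\beta)^T. \tag{11}$$

### 5.3 Extrapolation

If $a,a'\in\Sigma_u$ differ in exactly $e$ coordinates, then

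$$p_\theta(a,a'):=\Pr_{v\sim_\theta u}[\pi_{uv}(a)=\pi_{uv}(a')]=\theta^e\,p_1(a,a').$$

For an integer $D\ge1$ and $i\in[D]$, put

$$\theta_i=\frac{D+i}{44D}\in\Big(\frac1{44},\frac1{22}\Big],\qquad \lambda_i=\prod_{j\ne i}\frac{\theta_j}{\theta_j-\theta_i}.$$

These are the Lagrange weights for evaluation at zero. Thus $\sum_i\lambda_i=1$, and $\sum_i\lambda_i\theta_i^e=0$ for $1\le e<D$. Also,

$$\sum_i|\lambda_i|\le\sum_{i=1}^D\frac{(2D)^{D-1}}{(i-1)!\,(D-i)!}=\frac{(4D)^{D-1}}{(D-1)!}\le11^D. \tag{12}$$

For $e\ge D$ this gives $|\sum_i\lambda_i\theta_i^e|\le 11^D22^{-D}=2^{-D}$. Consequently, for all $a,a'\in\Sigma_u$,

$$\Big|\mathbf 1[a=a']-\sum_i\lambda_i\,p_{\theta_i}(a,a')\Big|\le2^{-D}. \tag{13}$$

### 5.4 The polytope

Let $J,c$ come from Lemma 5, and let $k$ be a large power of two. Let $D$ be the least integer with $2^{-D}\le c/(2k)$. Choose $T=O(\log k)$ so that

$$3D\cdot22^{2D}\Big(1-\frac{1-\beta}{44}\Big)^T\le k^{-2}. \tag{14}$$

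The variables are $\mu_u\in\mathbb R^{\Sigma_u}$ and $\nu_v\in\mathbb R^{\Sigma_v}$, for all left and right questions. There are three kinds of constraints.

1. $|\langle s,\mu_u\rangle|\le1$ and $|\langle s,\nu_v\rangle|\le1$, for all $s$ in a 4-wise independent family on the relevant label set. By (1), these imply $|\mu_u|^2\le3$ and $|\nu_v|^2\le3$.
2. $|\langle s,\mu_u\rangle|\le1$, for all $s$ in the set $H$ that Lemma 5 gives for $\Sigma_u$.
3. For every $u$ and every $a\in\Sigma_u$,
$$\Big|\mu_u(a)-\sum_i\lambda_i\,\mathbb E_{v\sim_{\theta_i}u}\,\nu_v(\pi_{uv}(a))\Big|\le2^{-D}.$$

All of these are centered slabs. The objective is $\mathbb E_u|\mu_u|^2$.

**YES case.** Let each $\mu_u$ and $\nu_v$ be the indicator vector of the label induced by a satisfying assignment. Constraints 1 and 2 hold with equality, and constraint 3 is (13). The objective equals $1$.

**NO case.** Take a feasible point. Call $u$ *heavy* if some label $a_u$ has $|\mu_u(a_u)|\ge c/k$. Recall that $c/k\ge2\cdot2^{-D}$. So for heavy $u$, constraint 3 and (12) give an index $i$ with

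$$\big|\mathbb E_{v\sim_{\theta_i}u}\,\nu_v(\pi_{uv}(a_u))\big|\ge22^{-D}.$$

Let the left player answer $a_u$ when $u$ is heavy. Let the right player answer each $b$ with probability at least $\nu_v(b)^2/3$, which is possible because $|\nu_v|^2\le3$. Using these strategies in all $D$ games and applying Jensen's inequality, we get

$$\sum_{i=1}^D\operatorname{val}(G_{\theta_i})\ge\tfrac13\,22^{-2D}\Pr[u\text{ is heavy}].$$

By (11) and (14), $\Pr[u\text{ is heavy}]\le k^{-2}$. Lemma 5 now yields

$$\mathbb E_u|\mu_u|^2\le\frac{1+\varepsilon}{2k\ln2J}+\frac3{k^2}.$$

Remove the weights as in Section 2, with $\zeta=k^{-2}$. For large $k$, we obtain $R^2\ge1$ in the YES case and $R^2\le(1+2\varepsilon)/(2k\ln2J)$ in the NO case.

**Size.** The number of inequalities and the construction time are at most $(2J)^k\,n^{O_\varepsilon(\log k)}$. Let $k$ be the least power of two above $C\log n\log\log n$, where $C=C(\varepsilon)$ is large. For large $n$ we then have $\ln m\le(1+\varepsilon)k\ln2J$, and the time is $n^{O(\log\log n)}$. The ratio between the values of $R$ in the two cases is at least

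$$\sqrt{\frac{2\ln m}{(1+\varepsilon)(1+2\varepsilon)}}.$$

Since $\varepsilon$ is arbitrary, Theorem 3 follows. ∎

## 6. Proof of Theorem 4

A *projection game* consists of a bipartite multigraph $(U,V,E)$, label sets $\Sigma_L,\Sigma_R$ of size at least two, and a possibly partial map $\pi_e:\Sigma_L\to\Sigma_R$ for each edge. An edge is satisfied if its map sends the left label to the right label. The value of the game is the largest fraction of edges satisfied by a labeling. Write $v(e)$ for the right endpoint of $e$.

We use three published results.

* **Moshkovitz–Raz [18]** (see also [8]). There is a constant $C$ such that, for any $\delta=\delta(n)\le1/2$, 3SAT instances of size $n$ reduce to distinguishing projection games of value $1$ from those of value at most $\delta$. The graph has size $n^{1+o(1)}\delta^{-O(1)}$, and both $\ln(2|\Sigma_L|)$ and $|\Sigma_R|$ are at most $\delta^{-C}$. The time is polynomial in the sizes of the graph and the label sets.
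* **Dinur–Steurer [10].** If a projection game has value at most $\rho$, its $t$-fold repetition has value at most $(2\sqrt\rho/(1+\rho))^{t/2}\le(4\rho)^{t/4}$.
* **Dinur–Fischer–Kindler–Raz–Safra [7]** (as restated in [9]). For fixed $\varepsilon>0$ and $\delta=2^{-(\log n)^{1-\varepsilon}}$, NP has PCP verifiers with $O(\log n)$ random bits, $O(1/\varepsilon)$ queries, alphabet size $\delta^{-O(1)}$, perfect completeness and soundness error $\delta$.

**Lemma 6.** Let $G$ be a projection game with left degrees at most $\Delta$, let $k\ge1$, and put $\Lambda=\ln(2|\Sigma_L|)$. In time $\operatorname{poly}(|E|,|\Sigma_L|)\,(\Delta|\Sigma_R|)^{O(k)}$ one can construct a symmetric polytope $Q\subseteq[-2,2]^{V\times\Sigma_R}$ for which

$$W=\max_{\nu\in Q}\ \mathbb E_{e\in E}|\nu_{v(e)}|^2$$

satisfies $W\ge1$ if $\operatorname{val}(G)=1$, and always satisfies

$$W\le100\,\frac\Lambda k+\frac k\Lambda\operatorname{val}(G).$$

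*Proof.* Let $S\subseteq\{\pm1\}^{\Sigma_R}$ be a 4-wise independent family. Impose $|\langle s,\nu_v\rangle|\le1$ for all $s\in S$ and $v\in V$, so that $|\nu_v|^2\le3$. For every $u\in U$, all edges $e_1,\dots,e_k$ at $u$ (repetitions allowed), and all $s_1,\dots,s_k\in S$, impose

$$\Big|\sum_j\langle s_j,\nu_{v(e_j)}\rangle\Big|\le1+\max_{a\in\Sigma_L}\Big|\sum_js_j(\pi_{e_j}(a))\Big|. \tag{15}$$

A term with an undefined projection counts as zero. The indicator vectors of a labeling that satisfies every edge are feasible, which proves the first assertion.

Now take $\nu\in Q$ and put $\theta=10\sqrt{\Lambda/k}$. Define

$$w_v=\mathbb E_{s\in S}\big[s\operatorname{sgn}\langle s,\nu_v\rangle\big],\qquad \operatorname{sgn}0:=1.$$

By (1), $|w_v|\le1$. Call an edge $e$ *heavy* if $|\nu_{v(e)}|>\theta$.

Fix a vertex $u$ with a heavy edge. Independently for $j\in[k]$, choose a uniform heavy edge $e_j$ at $u$ and a uniform $s\in S$, and put $s_j=s\operatorname{sgn}\langle s,\nu_{v(e_j)}\rangle$. By (1), the left side of (15) has expectation at least $k\theta/\sqrt3$.

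For each $a$, the terms $s_j(\pi_{e_j}(a))$ are independent, lie in $[-1,1]$, and have mean

$$M_a=\mathbb E_{e\text{ heavy at }u}\,w_{v(e)}(\pi_e(a)).$$

By Hoeffding's lemma and the standard bound on a maximum of subgaussian variables, the right side of (15) has expectation at most $1+k\max_a|M_a|+\sqrt{2k\Lambda}$. Therefore

$$\max_a|M_a|\ge\frac\theta{\sqrt3}-\frac1k-\sqrt{\frac{2\Lambda}k}\ge\frac\theta3.$$

Label $u$ by a maximizing $a$. Label each $v$ by $b$ with probability at least $w_v(b)^2$. Jensen's inequality gives $\operatorname{val}(G)\ge\Pr[e\text{ is heavy}]\,\theta^2/9$. Hence

$$\mathbb E_e|\nu_{v(e)}|^2\le\theta^2+27\operatorname{val}(G)/\theta^2,$$

which implies the stated bound. ∎

### Proof of (a)

Assume $\varepsilon<1/2$ and put $L=(\log n)^\varepsilon$. Apply [18] with $\delta=L^{-1/C}$. The logarithms of both alphabet sizes are then $O(L)$.

We first reduce the left degree to $\Delta_0=\lceil|\Sigma_L|\delta^{-3}\rceil$. Choose a prime $p>\max(\Delta_0,|E|/\delta)$ that is polynomial in $n$. For each $u$, map $\mathbb F_p$ onto the edges at $u$ as evenly as possible. For each $(x,y)\in\mathbb F_p^2$, make $\deg(u)$ copies of $u$. Give each copy the edges indexed by $x+jy$, for $j\in[\Delta_0]$.

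A game of value $1$ still has value $1$. For soundness, fix a right labeling and a label of $u$. The uneven map changes the fraction of satisfied edges at $u$ by at most $\delta$. The points $x+jy$ are pairwise independent, so by Chebyshev's inequality a further error above $\delta$ has probability at most $\delta/|\Sigma_L|$. A union bound over the labels shows that the value increases by at most $3\delta$.

Next, repeat the game a constant number of times. By [10], its value in the NO case falls below $(\log n)^{-2}$. The size stays polynomial, and the logarithms of the left degree and the alphabet sizes stay $O(L)$.

Apply Lemma 6 with $k=\lfloor(\log n)/L\rfloor$. This takes polynomial time, so $\log m=O(\log n)$. In the NO case, $W=O(L^2/\log n)$. After removing the weights, the gap in $R$ is $\Omega((\log m)^{1/2-\varepsilon})$. As $\varepsilon$ is arbitrary, (a) follows.

### Proof of (b)

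Apply [18] with $\delta=n^{-\gamma}$, and then Lemma 6 with $k=\lceil\Lambda/\sqrt\delta\rceil$. Choose the absolute constant $\gamma>0$ small enough that $k\le n^{1/5}$.

The dimension is $d=n^{O(1)}$, and in the NO case $W=O(\sqrt\delta)$. The gap in $R$ is thus $\Omega(n^{\gamma/4})$, which exceeds $d^c$ for an absolute constant $c>0$.

The construction takes time $2^{O(n^{1/5}\log n)}$. A 3-CNF formula on $N$ variables has size $n=O(N^3\log N)$, so this time is $2^{o(N)}$. A polynomial-time $d^c$-approximation would therefore contradict ETH.

### Proof of (c)

Take the verifier of [7], with $t=O(1/\varepsilon)$ queries. For each proof position $x$, introduce a probability vector $\nu_x$ on the alphabet. For each random string $\omega$, introduce a probability vector $\mu_\omega$ on the accepting assignments to the queried positions. Require its marginals to be the corresponding vectors $\nu_x$. This is a polytope of polynomial size; if it is empty, reject. The objective is $\mathbb E_\omega|\mu_\omega|^2$, and in the YES case its maximum is $1$.

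Given a feasible point, sample a proof independently from the $\nu_x$. On random string $\omega$, it is accepted with probability at least $\|\mu_\omega\|_\infty^t$. In the NO case, therefore,

$$\mathbb E|\mu_\omega|^2\le\mathbb E\|\mu_\omega\|_\infty\le\big(\mathbb E\|\mu_\omega\|_\infty^t\big)^{1/t}\le\delta^{1/t}.$$

The gap in $R$ is $2^{\Omega((\log d)^{1-\varepsilon})}$. As $\varepsilon$ is arbitrary, (c) follows. ∎

## 7. Radii and other norms

**Corollary 7.** The width of $m$ points in Euclidean space is NP-hard to approximate within $(\log m)^{1/2-\varepsilon}$. It cannot be approximated in polynomial time within $(1-\varepsilon)\sqrt{2\ln m}$ unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log\log n)})$. The same statements hold for the inradius of the convex hull of the points, and for the diameter and circumradius of a symmetric polytope with $m$ inequalities.

*Proof.* Normalize a symmetric instance to $P=\{x:|\langle a_i,x\rangle|\le1\}$. Its circumradius is $R(P)$ and its diameter is $2R(P)$. The polytope $\operatorname{conv}\{\pm a_i\}$ has inradius

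$$\min_{|z|=1}\max_i|\langle a_i,z\rangle|=1/R(P)$$

and width $2/R(P)$. Apply Theorems 3 and 4(a). ∎

The width of an arbitrary set of $m$ points has an $O(\sqrt{\log m})$-approximation [19, 21], so the second bound is tight up to a constant factor.

**Corollary 8.** For each fixed $1\le p<\infty$, Theorems 3 and 4 also hold for maximizing $\|x\|_p$. Here "symmetric" means $P=-P$, the factor in Theorem 3 becomes $c_p\sqrt{\log m}$ for some $c_p>0$, and the exponent in Theorem 4(b) depends on $p$.

*Proof.* Let $w\ge\max(4,p)$ be an even integer, and let $S\subseteq\{\pm1\}^d$ be a $w$-wise independent family of size $d^{O(w)}$. By (1) and the bound on the $w$-th moment,

$$|x|/\sqrt3\le\big(\mathbb E_{s\in S}|\langle s,x\rangle|^p\big)^{1/p}\le\sqrt w\,|x|.$$

The map $x\mapsto(\langle s,x\rangle)_{s\in S}$ is injective. The image of $P$ therefore has an efficiently computable description with $m+d^{O(w)}=m^{O(1)}$ inequalities, and each gap changes by at most a constant factor. ∎
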